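\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\mesh}{mesh}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title{A continuum of answers to Gromov's dimension comparison problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for $k\ge2$ the least Hausdorff dimension of a $k$-dimensional compact subset of a step two Carnot group can be any real number between $k$ and $(1+\epsilon)k$. Here $k$-dimensional refers to cohomological dimension over a fixed field. In particular every sufficiently large real number occurs, and smooth submanifolds need not be extremal.
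\end{abstract}

\section{Introduction}

Let $G$ be a Carnot group and let $\dim_H$ be the Hausdorff dimension given by a homogeneous metric. Gromov \cite{G} asked how $\dim_H X$, for $X\subset G$, is constrained by the Euclidean and topological dimensions of $X$. For the Euclidean Hausdorff dimension this was settled by Balogh, Rickly and Serra Cassano \cite{BRSC} and Balogh and Tyson \cite{BT} in the first Heisenberg group, and by Balogh, Tyson and Warhurst \cite{BTW} in general. The answer is a pair of piecewise linear functions determined by the dimensions of the layers. Mattila and Venieri \cite{MV} and Venieri \cite{V} studied the geometry of the extremal sets.

The topological part of the problem is to find the least Hausdorff dimension of a $k$-dimensional set. In the Heisenberg group $\mathbb H^n$ Gromov showed that it is $k$ for $k\le n$ and $k+1$ for $k>n$. His methods, and Rumin's, give integer lower bounds in other groups, see \cite{P2}. Among smooth $k$-dimensional submanifolds the least dimension is always an integer, because each of them has an open piece of integer dimension, see \cite{G}, 0.6.B, and \cite{MaV}. One might therefore expect an algebraic formula for the answer. We show that it can be an arbitrary real number.

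Fix a field $\F$, for example $\mathbb Q$ or $\mathbb Z/2$. Let $\dim_\F$ be the cohomological dimension over $\F$, which is the usual dimension for topological manifolds and polyhedra, and put
$$D_k(G)=\inf\{\dim_H X: X\subset G\ \text{compact},\ \dim_\F X\ge k\}.$$
Theorem \ref{main} and Example \ref{ex} give the following.

\medskip
\emph{There is $\epsilon>0$ such that for every integer $k\ge2$ and every real number $d$ with $k<d\le(1+\epsilon)k$ there is a step two Carnot group $G$ with
$$D_k(G)=d.$$
The infimum is attained by a compact set of topological dimension $k$.}
\medskip

Thus every sufficiently large real number is of the form $D_k(G)$. For $k=2$ the layers of all our groups have dimensions $18$ and $36$. If $d$ is not an integer, the extremal set has smaller Hausdorff dimension than every smooth $k$-dimensional submanifold. So smooth submanifolds also fail to be extremal among the sets of topological dimension $k$. We do not determine the exact infimum over that larger class, and we do not know whether $D_k(G)$ depends on $\F$.

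The closest earlier result on lower bounds is by David and Le Donne \cite{DL}: a compact set of topological dimension $k$, finite $\mathcal H^k$ measure and positive lower density has a rectifiable part. See \cite{D} for a related Euclidean dimension estimate. We need a bound with an exact non-integer exponent. It comes from a density estimate for minimal chains (Theorem \ref{density}), which shows that lower bounds can be tested on finitely many flat squares (Theorem \ref{lower}). In the opposite direction, cheap fillings of all these squares can be iterated to give a fractal surface. The iteration is in the spirit of Young \cite{Y} and Wenger and Young \cite{WY}, and the underlying group is a central product as in \cite{OS}, \cite{Y} and \cite{W}. In Theorem \ref{two} we use Brouwer's fixed point theorem to perturb the group law so that the two bounds meet.

\section{Preliminaries}

Let $\omega:\R^{n_1}\times\R^{n_1}\to\R^{n_2}$ be bilinear and skew-symmetric, with $|\omega(x,x')|\le2|x||x'|$. The group $G=G(\omega)$ is $\R^{n_1}\times\R^{n_2}$ with
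$$(x,\xi)\cdot(x',\xi')=(x+x',\xi+\xi'+\omega(x,x')),$$
the dilations $r(x,\xi)=(rx,r^2\xi)$, and the metric
$$d(p,q)=\|p^{-1}\cdot q\|,\qquad \|(x,\xi)\|=\max\{|x|,|\xi|^{1/2}\}.$$
It is a Carnot group if the values of $\omega$ span $\R^{n_2}$. We identify $\R^{n_1}$ with $\R^{n_1}\times\{0\}$. A linear $2$-plane in $\R^{n_1}$ is \emph{isotropic} if $\omega$ vanishes on it. It is then a subgroup isometric to $\R^2$.

We write $B(p,r)$ for a closed ball, $Y(r)$ for the closed $r$-neighbourhood of $Y$, and $N(Y,r)$ for the least number of $r$-balls covering $Y$. The Lebesgue measure of $B(p,r)$ is a constant times $r^{n_1+2n_2}$. Constants $C$ depend only on $n_1$ and $n_2$.

For a compact metric space $X$, $\dim_\F X$ is the largest $k$ such that $H^k_c(U;\F)\ne0$ for some open $U\subset X$. We refer to \cite{Dr} for its basic properties. It is additive under products, it satisfies the countable closed sum theorem, and $\dim_\F X\le\dim_{\rm top}X\le\dim_HX$. Moreover, $\dim_\F X\ge2$ if and only if $\check H^1(X;\F)\to\check H^1(A;\F)$ fails to be onto for some closed $A\subset X$.

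A \emph{chain} is a finite oriented simplicial chain with coefficients in $\F$, where every finite subset of $G$ counts as a simplex. Every map of $G$ to itself acts on chains. We write $\sigma\in T$ if the simplex $\sigma$ has a non-zero coefficient in $T$. The diameter of $\sigma$ is $|\sigma|$, the largest such diameter is $\mesh T$, and the set of vertices of $T$ is $\spt T$. By duality and the Vietoris description of \v Cech homology, if $X\subset G$ is compact and $\dim_\F X\ge2$, there are a closed $A\subset X$ and $0<\eta<1$ with the following property.
\begin{itemize}
\item[(V)] For every $\delta>0$ some $1$-cycle in $A$ bounds a chain of mesh at most $\delta$ in $X$, but no chain of mesh at most $\eta$ in $A(\eta)$.
\end{itemize}

For $2\le s\le3$ and $\delta\ge0$ we define the \emph{cost} of a chain $T$, and the \emph{length} and filling cost of a $1$-cycle $z$, by
$$M_{s,\delta}(T)=\sum_{\sigma\in T}(|\sigma|+\delta)^s,\qquad \ell(z)=\sum_{e\in z}(|e|+\delta),\qquad \Fill_{s,\delta}(z)=\inf_{\partial T=z}M_{s,\delta}(T).$$
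We often omit the subscripts. These quantities are subadditive, increasing in $\delta$, and unchanged under multiplication by non-zero elements of $\F$. The measure $\mu_T$ is obtained by placing, for each $\sigma\in T$, the mass $(|\sigma|+\delta)^s$ at every vertex of $\sigma$.

A $2$-chain is \emph{$\rho$-minimal} if it has the least cost among the chains of mesh at most $\rho$ with the same boundary. Let $\delta>0$. A bound on the cost bounds the number of triangles, and components that miss the boundary can be discarded. Hence only finitely many combinatorial types, with vertices in a bounded set, have to be considered. It follows that any chain of mesh at most $\rho$ can be replaced by a $\rho$-minimal one. It also follows that for fixed $z$ the infimum $\Fill_{s,\delta}(z)$ is attained and is continuous in $\omega$.

If $v$ moves the vertices of a $1$-cycle $z$ by at most $\rho$, the usual prism, with two triangles for each edge, gives
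\begin{equation}\label{prism}
\Fill(z-vz)\le C\sum_{e\in z}(|e|+\rho+\delta)^s.
\end{equation}
We need a better estimate when $\rho$ is large.

\begin{lemma}\label{move}
Let $z$ be a $1$-cycle and let $v$ map $\spt z$ into a $\rho$-separated set, moving points by at most $10\rho$. Then $z-vz=\partial R$, where $\mesh R\le C(\mesh z+\rho)$ and, with $r_j=2^{-j}\rho$,
$$M(R)\le CM(z)+C\sum_{j\ge0}N(\spt z,r_j)r_j^s.$$
\end{lemma}

\begin{proof}
For $e\in z$ let $j(e)\ge0$ be the first index with $r_j\le|e|+\delta$, and let $J=\max j(e)$. Put $v_0=v$ and $v_{J+1}=\mathrm{id}$. For $1\le j\le J$ let $v_j$ be a nearest point map onto a maximal $r_j$-separated subset of $\spt z$. For $e=[p,q]$ let $q_j(e)$ be the closed quadrilateral with vertices $v_{j+1}p,v_{j+1}q,v_jq,v_jp$. As $z$ is a cycle, $z-vz$ is the sum of all $q_j(e)$, $0\le j\le J$, taken with the coefficients of $z$.

The polygon $\sum_{j\ge j(e)}q_j(e)$ is filled by a fan from $p$, a fan from $q$ and two more triangles. The diameters in the fans are bounded by a geometric sequence, so the cost is at most $C(|e|+\delta)^s$. If $j<j(e)$, then $q_j(e)$ has diameter at most $Cr_j$ and $\delta<r_j$. By separation there are at most $CN(\spt z,r_j)$ different quadrilaterals of this kind. Each is filled at cost $Cr_j^s$, whatever its total coefficient.
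\end{proof}

The connected components of the graph of $z$ are cycles. For a connected cycle, $N(\spt z,r)\le C\ell(z)/r$ when $r\le\ell(z)$. Taking $v$ constant on each component we get, for every $1$-cycle,
\begin{equation}\label{iso}
\Fill(z)\le C\ell(z)^s.
\end{equation}
If all components have length at least $\rho$ and $v$ is as in the lemma, we get
\begin{equation}\label{long}
\Fill(z-vz)\le CM(z)+C\rho^{s-1}\ell(z).
\end{equation}

Let $u:G\to\R$ be $1$-Lipschitz. Let $T^h$ be the part of $T$ formed by the simplices on which $u\le h$, and define the slice
$$\langle T,u,h\rangle=\partial(T^h)-(\partial T)^h.$$
A simplex $\sigma$ contributes at most one face to the slice, and only if it is \emph{cut}, that is, $\min_\sigma u\le h<\max_\sigma u$. This happens for a set of $h$ of measure at most $|\sigma|$.

\begin{lemma}\label{cut}
Let $T$ be a $2$-chain, let $0<\delta\le\rho$, and let $v$ map $\spt T$ into a $\rho$-separated set, moving points by at most $\rho$. Let $I$ be an interval such that $u(\spt\partial T)$ lies entirely on one side of $I(\rho)$. Let $T_I$ consist of the $\sigma\in T$ for which $[\min_\sigma u,\max_\sigma u]$ meets $I(\rho)$, and suppose that $N(\spt T_I,r)\le\Theta r^{-s}$ for $r\le\rho$. Then for $h\in I$ we have $\langle T,u,h\rangle-\langle vT,u,h\rangle=\partial R_h$, where $\mesh R_h\le C(\mesh T+\rho)$ and
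$$\int_IM(R_h)\,dh\le C\Theta\rho+C\mesh(T_I)M(T_I).$$
\end{lemma}

\begin{proof}
The slice $z=\langle T,u,h\rangle$ is a cycle, and
$$N(\spt z,r)\le N(\spt T_I\cap\{|u-h|\le r\},r)+2\#\{\sigma\ \text{cut}:|\sigma|>r\}.$$
The integral over $h$ of the first term is at most $C\Theta r^{1-s}$. So Lemma \ref{move} fills $z-vz$ within the required bound.

Next, $vz-\langle vT,u,h\rangle$ is the boundary of $v(T^h)-(vT)^h$. This chain consists of triangles $v\sigma$, $\sigma\in T_I$, with $|\max_{v\sigma}u-h|\le\rho$, so each of them occurs for a set of $h$ of measure at most $2\rho$. At most $C\Theta\rho^{-s}$ of these triangles have diameter at most $4\rho$. The others satisfy $2\rho\le|\sigma|$ and $|v\sigma|\le2|\sigma|$. The estimate follows.
\end{proof}

\section{The theorems}

Let $\theta$ be the reciprocal of a positive integer. Let $Q_1,\dots,Q_m\subset\R^{n_1}$ be planes with chosen orthonormal bases. Let $\square_i$ be the $1$-cycle obtained by dividing the boundary of the square $[-1,1]^2\subset Q_i$ into edges of Euclidean length $\theta^2$. We say that Carnot groups $G_t=G(\omega_t)$, $t\in[0,1]^m$, form a \emph{$\theta$-family} if $\omega_t$ is continuous in $t$ and the following hold.
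\begin{itemize}
\item[(A)] The isotropic planes of $G_t$ are exactly the $Q_i$ with $t_i=0$.
\item[(B)] If $2<s<3$ and $\Fill_{s',0}(\square_i)\le\sqrt\theta$ in $G_t$ for all $i$ and all $s'\in(s,3]$, then $G_t$ contains a compact set $X$ with $\dim_\F X\ge2$ and upper box dimension at most $s$.
\end{itemize}
In this section we fix a $\theta$-family, with $\theta$ sufficiently small in terms of $n_1$ and $n_2$. Such families exist by Example \ref{ex}. We shall consider the following condition on $t$, $s$ and $\delta$:
\begin{equation}\label{H}
\Fill_{s,\delta}(\square_i)\ge\theta\ \text{ in $G_t$ for every $i$ with $t_i\le1/2$.}
\end{equation}

\begin{theorem}\label{density}
There are $c>0$ and $0<\epsilon_0<1$ with the following property. Let $2\le s\le2+\epsilon_0$ and $\delta>0$, and suppose that \eqref{H} holds. Let $T$ be a $\rho$-minimal chain in $G_t$, let $p\in\spt T$, and let $0<r\le\rho\le1$. If $B(p,r)$ does not meet $\spt\partial T$, then
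$$\mu_T(B(p,r))\ge cr^s.$$
\end{theorem}

\begin{proof}
Fix a small $c$, depending only on $\theta,n_1,n_2$. Suppose there are counterexamples with $s_n\to2$. We may assume that their parameters converge to some $t$. Their metrics $d_n$ then converge locally uniformly to the metric of $G_t$.

\emph{Step 1. Normalization.} The estimate is trivial for $r\le\delta$. So in each counterexample we can choose a ball where it fails, such that it holds for all eligible balls of at most half the radius. Translate and dilate this ball to $B(0,8)$. This increases $\delta$, to $\delta_n$ say, so \eqref{H} remains true. Let $T_n$ be the part of the chain with all vertices in $B(0,4)$, and put $\mu_n=\mu_{T_n}$. The lower bound for the smaller balls and the upper bound for $B(0,8)$ give
\begin{equation}\label{norm}
M(T_n)\le Cc,\qquad\mesh T_n\le Cc^{1/3},\qquad N(\spt T_n,r)\le Cr^{-s_n}\quad(r\le1).
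\end{equation}
Also $\partial T_n$ lies outside $B(0,7/2)$. Let $u_n=d_n(0,\cdot)$ and $I=(2,5/2)$. For $h\in I$ we have $M(T_n^h)\ge\mu_n(B(0,1))/3\ge c/3$. A chain of cost less than $c/3$ has mesh less than $1$, so minimality gives
\begin{equation}\label{goal}
\Fill(\langle T_n,u_n,h\rangle)\ge c/3\qquad(h\in I).
\end{equation}
We shall contradict this.

If $\delta_n$ is bounded below along a subsequence, then $M_{2,\delta_n}(T_n)\le Cc$ for large $n$ in it. Some slice then has length at most $Cc$, and \eqref{iso} contradicts \eqref{goal}. Hence $\delta_n\to0$.

Choose $\rho_n\ge\delta_n$ with $\rho_n\to0$ and $\rho_n^{2-s_n}\le2$. Let $U_n$ be the image of $T_n$ under a nearest point map onto a maximal $\rho_n$-separated subset of $\spt T_n$. Call $\tau\in U_n$ \emph{large} if $|\tau|>4\rho_n$. It is then the image of some $\sigma\in T_n$ with $|\tau|\le2|\sigma|$. By \eqref{norm},
\begin{equation}\label{area}
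\sum_{\tau\in U_n}|\tau|^2\le C,\qquad\sum_{\tau\ \rm large}|\tau|^2\le Cc,\qquad\sum_{\tau\in U_n}|\tau|^3\le Cc^{4/3}+o(1).
\end{equation}
Let $\nu_n$ place the mass $|\tau|^2$ at the vertices of each $\tau\in U_n$. We may assume that $\mu_n\to\mu$ and $\nu_n\to\nu$ weakly.

\emph{Step 2. Limits of double slices.} We adapt the slicing proofs of rectifiability in \cite{AK} and \cite{Wh}. Fix $a\in G_t$. Put $w_n=-d_n(a,\cdot)$, $\pi_n=(u_n,w_n)$ and $\pi=\lim\pi_n$. For $y\in I\times\R$ define the $0$-chain
$$S_n(y)=\langle\langle U_n,u_n,y_1\rangle,w_n,y_2\rangle.$$
A triangle $\tau$ contributes at most one vertex, and only if $y$ lies in the smallest axis-parallel rectangle containing $\pi_n(\tau)$. This rectangle has sides at most $|\tau|$, so $\int\#\spt S_n(y)\,dy\le C$.

For $q$ in a countable dense set let $\chi_n^q(y,r)$ be $1$ if the coefficients of $S_n(y)$ in $B(q,r)$ have non-zero sum, and $0$ otherwise. For each $\tau$ draw, within its rectangle, the six axis-parallel segments through the points of $\pi_n(\tau)$. Let $\lambda_n$ be the sum over $\tau$ of $|\tau|$ times the length measure on these segments. Its total mass is at most $C$.

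If $y$ and $y'$ differ in one coordinate, then $S_n(y')-S_n(y)=\partial L$, where each edge of $L$ belongs to a triangle one of whose segments is crossed by $[y,y']$. For the second coordinate take $L=z^{y_2'}-z^{y_2}$, where $z=\langle U_n,u_n,y_1\rangle$ and the superscripts refer to $w_n$. For the first take $L=-\langle U_n^{y_1'}-U_n^{y_1},w_n,y_2\rangle$. In both cases
$$\int_0^\infty|\chi_n^q(y,r)-\chi_n^q(y',r)|\,dr\le\sum_{e\in L}|e|.$$
As a function of $r$, $\chi_n^q(y,r)$ has at most $\#\spt S_n(y)$ jumps. Thus the $\chi_n^q$ are locally bounded in $BV$, and along a subsequence $\chi_n^q\to\chi^q$ almost everywhere for every $q$, and $\lambda_n\to\lambda$. Each function $g(y)=\int_0^R\chi^q(y,r)\,dr$ satisfies $|Dg|\le C\lambda$. If $\lambda^*$ is the maximal function of $\lambda$, then at Lebesgue points
\begin{equation}\label{lusin}
|g(y)-g(y')|\le C(\lambda^*(y)+\lambda^*(y'))|y-y'|.
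\end{equation}
See \cite{AFP} for these facts on $BV$ functions.

For almost every $y$ we have $\chi_n^q(y,\cdot)\to\chi^q(y,\cdot)$ almost everywhere for all $q$, and $\#\spt S_n(y)$ is bounded along some subsequence. Refine any such subsequence so that the points of $S_n(y)$ converge, and so that for each limit point the sum of the coefficients tending to it is always zero or always non-zero. Let $E_y$ be the finite set of limit points of the second kind. For almost all $r$, the value $\chi^q(y,r)$ is $0$ if $B(q,r)$ misses $E_y$, and it is $1$ if $B(q,r)$ contains exactly one point of $E_y$. Hence $E_y$ is independent of the subsequence and depends measurably on $y$.

Fix a ball $B(q_0,R)$ and a bound for $\lambda^*(y)$. Consider the $y$ for which $E_y\cap B(q_0,10R)$ is a single point $f(y)$, lying in $B(q_0,R)$. For $q\in B(q_0,R)$ we have $\int_0^{2R}\chi^q(y,r)\,dr=2R-d(q,f(y))$. By \eqref{lusin}, $f$ is Lipschitz outside a null set. Countably many such maps account for all points of $E_y$, for almost all $y$.

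\emph{Step 3. The use of the squares.} We claim that for Borel sets $O$,
\begin{equation}\label{claim}
\int\#(E_y\cap O)\,dy\le C\mu(O)/\theta.
\end{equation}
If $p\in E_y$, it is a limit of vertices of triangles $\tau_n$ contributing to $S_n(y)$, and $\limsup|\tau_n|^2\le C\mu(\{p\})$. Therefore $|\pi(p)-y|^2\le C\mu(\{p\})$. This proves \eqref{claim} for the atoms of $\mu$. Up to a null set of $y$, the remaining points form countably many disjoint sets $f(Z)$, where $f$ is as in Step 2, $Z\subset\R^2$ is compact and $\pi\circ f=\mathrm{id}$. By the density theorem (\cite{F}, 2.10.19) and the Lipschitz property of $\pi$, it suffices to prove that for almost every $y_0\in Z$ the point $p=f(y_0)$ satisfies
\begin{equation}\label{dens}
\mu(B(p,11r))\ge\theta r^2/2\quad\text{for all small }r.
\end{equation}

We may assume that $y_0$ is a density point of $Z$ and, by the same theorem, that
$$(\mu+\nu)(B(p,r))=O(r^2),\qquad(\mu+\nu)(B(p,r)\setminus f(Z))=o(r^2).$$
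By Pansu's theorem (\cite{P1}, and \cite{Ma} for maps defined on subsets) we may also assume that $f$ is approximated to first order at $y_0$ by a homogeneous homomorphism. This homomorphism is injective because $\pi\circ f=\mathrm{id}$, so its image is an isotropic plane. By (A) this is some $Q_i$ with $t_i=0$. Thus \eqref{H} applies to $\square_i$ for large $n$.

We choose a small $\eta>0$, then $r$ small, then $n$ large. The implied constants below may depend on $p$ and $f$, but not on $\eta,r,n$. We work in the $n$th group and put $\Pi=p\cdot Q_i$ and $B=B(p,10r)$. Then $(\mu_n+\nu_n)(B)=O(r^2)$ and $\nu_n(B\setminus\Pi(\eta r))\le\eta^2r^2$. The triangles of $T_n$ and $U_n$ with a vertex in $B$ have diameter at most $\eta r$, since larger ones would produce an atom of $\mu$, and the atoms lie outside $f(Z)$.

For a point $q$ let $x_1,x_2$ be the coordinates along $Q_i$ of the horizontal part of $p^{-1}\cdot q$, and put
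$$\varphi(q)=\max\{|x_1|,|x_2|,\dist(q,\Pi)\}.$$
This function is $1$-Lipschitz and $\{\varphi\le5r/2\}\subset B$. By Lemma \ref{cut} and Chebyshev's inequality we find $h\in[r,2r]$ such that $z=\langle U_n,\varphi,h\rangle$ satisfies
\begin{equation}\label{level}
\Fill(\langle T_n,\varphi,h\rangle-z)=O(\eta r^2),\quad\ell(z)=O(r),\quad\nu_n(\{|\varphi-h|\le\eta r\})=O(\eta r^2),
\end{equation}
and such that the edges of $z$ with a vertex outside $\Pi(\eta r)$ have total length $O(\eta^2r)$.

A component of $z$ of length at least $\eta r$ therefore lies in $\Pi(2\eta r)$. Since $h-\eta r\le\varphi\le h$ on $\spt z$, it lies within $C\eta r$ of the perimeter of the square $p\cdot[-h,h]^2\subset\Pi$. Subdivide $p\cdot h\square_i$ into a polygon $z'$ whose steps are about a large constant times $\eta r$. Fill the components of $z$ shorter than one step by \eqref{iso}, and move the others to the nearest vertices of $z'$ by \eqref{long}. Only $O(1/\eta)$ edges, of length $O(\eta r)$, can result, and we replace each of them by an arc of $z'$. Every cycle in the graph of $z'$ is a multiple of $z'$. So for some $\alpha\in\F$,
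\begin{equation}\label{alpha}
\Fill_{2,\delta_n}(z-\alpha z')=O(\eta r^2).
\end{equation}

We show that $\alpha\ne0$. Otherwise let $R$ be the filling in \eqref{alpha} and let $V$ be the part of $U_n$ in $\{\varphi\le h\}$. Then $V-R$ is a cycle, so the coefficients of each of its double slices sum to zero. For $y$ outside a set of measure $O(\eta r^2)$ the following hold: the double slice of $R$ vanishes, no triangle with a vertex in $\{|\varphi-h|\le\eta r\}$ contributes to $S_n(y)$, and $\#\spt S_n(y)\le1/(\eta r^2)$. For these $y$ the part of $S_n(y)$ in $\{\varphi\le h\}$ has coefficient sum zero and is $\eta r$-separated from the rest.

Now suppose that $y\in Z$ and $f(y)\in B(p,r/2)$. Then $f(y)$ is the only point of $E_y$ in $B(p,11r)$. By the definition of $E_y$, the situation just described occurs for only finitely many $n$. Such $y$ form a set of measure at least $c'r^2$, with $c'>0$ independent of $\eta$ and $r$. For small $\eta$ it follows that $\alpha\neq0$ for all large $n$.

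By \eqref{iso}, $\Fill(z'-p\cdot h\square_i)\le C\theta^2r^2$. Using \eqref{H}, scaling, \eqref{level} and \eqref{alpha}, we get
$$\theta h^{s_n}\le\Fill(p\cdot h\square_i)\le\mu_n(B)+C\theta^2r^2+O(\eta r^2).$$
As $\theta$ and $\eta$ are small, letting $n\to\infty$ gives \eqref{dens}, and so \eqref{claim}.

\emph{Step 4. A cheap filling.} We use a random partition by balls, as in \cite{GKL}. Let $\kappa=c^2$ and let $a_1,a_2,\dots$ be a maximal $\kappa$-separated subset of $B(0,3)\subset G_t$. We apply Steps 2 and 3 to each of these finitely many points. Choose $h\in I$ and $r_j\in[2\kappa,3\kappa]$ uniformly and independently. Let $B_j$ be the open $d_n$-ball with centre $a_j$ and radius $r_j$, and let $v(q)=a_j$ for the first $j$ with $q\in B_j$. Put $z=\langle U_n,u_n,h\rangle$. By \eqref{area}, $\E\ell(z)\le C$ and $\E M(z)\le Cc^{4/3}+o(1)$.

A component of $z$ of length $l<\kappa$ is filled at cost $C\kappa l$. Its image under $v$ is non-zero with probability at most $Cl/\kappa$, and it is then filled at cost $C\kappa^2$. To the other components we apply \eqref{long}. Together with Lemma \ref{cut} and \eqref{norm}, this gives
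\begin{equation}\label{first}
\E\Fill(\langle T_n,u_n,h\rangle-vz)\le Cc^{4/3}+o(1).
\end{equation}

It remains to estimate $\ell(vz)$. For $j<k$ let $\Sigma_{jk}$ be the sum of the coefficients of $S_n(h,-r_j)$ in the cell $v^{-1}(a_k)$, where $S_n$ is formed with $a=a_j$. Up to sign it is the sum of the coefficients of the edges of $z$ going from $B_j$ to this cell. It is thus, up to sign, the coefficient of $[a_j,a_k]$ in $vz$, unless one of these edges is cut by two of the spheres.

Call an edge \emph{bad} if it is cut by two spheres or is longer than $\kappa$. This has probability at most $C\min\{1,|e|^2/\kappa^2\}$. A bad edge $e$ is counted in at most $C$ sums $\Sigma_{jk}$, all with $d_n(a_j,a_k)\le|e|+6\kappa$. By \eqref{area} the expected contribution of these pairs to $\ell(vz)$ is at most
$$C\sum_{\tau\in U_n}|\tau|^2\min\{1,|\tau|/\kappa\}\le Cc+o(1).$$

Every other edge $[a_j,a_k]$ of $vz$ has diameter at most $7\kappa$ and $\Sigma_{jk}\ne0$. Fix $y=(h,-r_j)$ such that $E_y$ misses $B(a_k,3\kappa)$. The points of $S_n(y)$ lie outside $B_j$, so whether they belong to the cell depends only on the other radii. Along any subsequence as in the definition of $E_y$, the other spheres almost surely avoid the limit points, and then $\Sigma_{jk}=0$ eventually. The set of $y$ with $\#\spt S_n(y)>K$ has measure at most $C/K$. Dominated convergence and \eqref{claim} therefore give
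$$\limsup_{n\to\infty}\mathbb P(\Sigma_{jk}\ne0)\le\frac{C\mu(B(a_k,3\kappa))}{\kappa\theta}.$$
Summing over the pairs we get $\E\ell(vz)\le Cc/\theta+o(1)$. By \eqref{iso}, \eqref{first} and Chebyshev's inequality, for large $n$ some $h\in I$ satisfies
$$\Fill(\langle T_n,u_n,h\rangle)\le Cc^{4/3}+C(c/\theta)^2.$$
For small $c$ this contradicts \eqref{goal}.
\end{proof}

\begin{theorem}\label{lower}
Let $2\le s\le2+\epsilon_0$ and suppose that \eqref{H} holds for every $\delta>0$. Then $D_2(G_t)\ge s$.
\end{theorem}

\begin{proof}
Suppose that $X$ is compact, $\dim_\F X\ge2$ and $\dim_HX<a<s$. Let $A$ and $\eta$ be as in (V). Put $q=n_1+2n_2$ and choose $b>0$ with $bq<s-a$. Let $r_l=\Lambda^{-l}$ and $\rho_l=r_l^{1+b}$, where $\Lambda$ is a large constant. Given a large $l_0$, cover $X$ by finitely many balls of radii $r_l$, $l_0<l\le L$, using at most $r_l^{-a}$ balls of radius $r_l$. Let $K_l$ be the union of $A$ and those balls that have radius at least $r_l$. Take $\delta=\rho_L$ and let $z$ be the cycle given by (V).

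For $l=L,\dots,l_0$ we construct chains $T_l',T_l''$ of mesh at most $\rho_l$ such that $\partial(T_l'+T_l'')=z$ and $\spt T_l'\subset K_l(r_l)$. The costs $m_l=M(T_l'')$ will satisfy
\begin{equation}\label{rec}
m_L=0,\qquad m_{l-1}\le(1+Cr_l^b/c)m_l+Cr_l^{s-a-bq}.
\end{equation}
For $T_L'$ we take the filling in $X$ given by (V).

Given the chains for $l$, replace $T_l''$ by a $\rho_l$-minimal chain. Its boundary lies in $K_l(r_l)$. Apply Lemma \ref{cut} to $T=T_l'+T_l''$, with $u=\dist(\cdot,K_l)$, $I=[3r_l,4r_l]$, $\rho=\rho_l$ and a nearest point map $v$ onto a maximal $\rho_l$-separated subset of $\spt T$. Here $T_I$ is part of $T_l''$, and by Theorem \ref{density} we can take $\Theta=Cm_l/c$. So $M(R_h)\le Cr_l^bm_l/c$ for some $h\in I$. Let $P$ be the prism with $\partial P=z-vz$. The chain
$$(T-T^h)+R_h+(vT)^h+P$$
has boundary $z$ and mesh at most $C\rho_l\le\rho_{l-1}$. Let $T_{l-1}'$ consist of $P$ and the triangles of $(vT)^h$ with a vertex in $K_{l-1}(4r_l)$, and let $T_{l-1}''$ be the rest. The other triangles of $(vT)^h$ lie within $4r_l$ of the balls of radius $r_l$, so there are at most $Cr_l^{-a}(r_l/\rho_l)^q$ of them. Since $T-T^h$ is part of $T_l''$, we obtain \eqref{rec}.

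By \eqref{rec}, $m_{l_0}$ is as small as we wish when $l_0$ is large. Replace $T_{l_0}''$ by an $\eta/2$-minimal chain. Its boundary lies in $A(r_{l_0})$, and by Theorem \ref{density} all its vertices are within $\eta/2$ of its boundary. Thus $z$ bounds a chain of mesh at most $\eta$ in $A(\eta)$, contrary to (V).
\end{proof}

\begin{rem}
Let $W\subset\R^{n_1}$ be a hyperplane containing none of the $Q_i$. The two proofs apply to the subgroups $W\times\R^{n_2}$ of $G_t$. These have no isotropic planes, so the sets $Z$ in Step 3 have measure zero and \eqref{H} is never used. Hence there is $0<\gamma<1$ such that $D_2(W\times\R^{n_2})\ge2+\gamma$ for all $t$.
\end{rem}

\begin{theorem}\label{two}
For every $s\in(2,2+\epsilon_0]$ there is $t\in[0,1]^m$ such that $D_2(G_t)=s$. The infimum is attained by a compact set of topological dimension $2$ and box dimension $s$.
\end{theorem}

\begin{proof}
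Let $\delta>0$ be small and let $f_i(t)$ be $\Fill_{s,\delta}(\square_i)$ computed in $G_t$. These functions are continuous. If $t_i=0$, the plane $Q_i$ is Euclidean. Triangulating the square with mesh comparable to $\delta$ and using \eqref{iso} along the edges of $\square_i$, we get
$$f_i(t)\le C\delta^{s-2}+C\theta^2<\theta.$$
By Brouwer's theorem the map of $[0,1]^m$ whose $i$th coordinate is
$$\min\{1,\max\{0,t_i+\theta-f_i(t)\}\}$$
has a fixed point $t^\delta$. None of its coordinates is zero. Hence
\begin{equation}\label{fix}
f_i(t^\delta)\le\theta\ \text{ for all }i,\qquad f_i(t^\delta)=\theta\ \text{ if }t_i^\delta<1.
\end{equation}
Let $t$ be a limit point of $t^\delta$ as $\delta\to0$, and restrict $\delta$ to the corresponding sequence.

If $t_i\le1/2$ and $\delta'>0$, then \eqref{fix} and monotonicity give $\Fill_{s,\delta'}(\square_i)\ge\theta$ in $G_{t^\delta}$ for small $\delta$. By continuity the same holds in $G_t$. Theorem \ref{lower} gives $D_2(G_t)\ge s$.

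For the upper bound let $T$ be a filling of $\square_i$ of least cost in $G_{t^\delta}$. By \eqref{fix} it has cost at most $\theta$, it is $1$-minimal, and Theorem \ref{density} applies to it. Thus
$$N(\spt T,\rho)\le C'\rho^{-s}\qquad(0<\rho\le1),$$
where constants $C'$ are independent of $\delta$ and $\rho$. Let $s<s'\le3$, and let $v$ be a nearest point map onto a maximal $\rho$-separated subset of $\spt T$. At most $C'\rho^{-s}$ triangles of $vT$ have diameter at most $4\rho$. Every other one is $v\sigma$ for some $\sigma\in T$ with $|v\sigma|+\rho\le3|\sigma|$. Add the prism \eqref{prism} between $\square_i$ and $v\square_i$, and note that $M_{s,\delta}(\square_i)\le3M_{s,\delta}(T)$. We get
$$\Fill_{s',\rho}(\square_i)\le C\theta+C'\rho^{s'-s}\quad\text{in }G_{t^\delta}.$$
Let first $\delta\to0$ and then $\rho\to0$. This gives $\Fill_{s',0}(\square_i)\le C\theta\le\sqrt\theta$ in $G_t$. By (B) there is a compact $X\subset G_t$ with $\dim_\F X\ge2$ and upper box dimension at most $s$. Its Hausdorff and box dimensions must equal $s$, and its topological dimension is $2$ because $s<3$.
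\end{proof}

\begin{theorem}\label{main}
There is $\epsilon>0$ such that for every integer $k\ge2$ and every $d\in(k,(1+\epsilon)k]$ there is a step two Carnot group $G$ with $D_k(G)=d$. The infimum is attained by a compact set of topological dimension $k$.
\end{theorem}

\begin{proof}
We first recall the cohomological form of the Hurewicz--Vainshtein formula. Let $\phi:X\to Y$ be a Lipschitz map between finite-dimensional compact metric spaces, with $\dim_\F X\ge k$. Then there are $j\ge0$ and a non-empty compact $Y'\subset Y$ such that
\begin{equation}\label{fib}
\dim_\F Y'\ge j,\qquad\dim_\F\phi^{-1}(y)\ge k-j\quad(y\in Y').
\end{equation}
Indeed, by the Leray spectral sequence (see \cite{B}) there are an open $U\subset X$ and $i+j\ge k$ with $H^j(Y;\mathcal S)\ne0$, where the sheaf $\mathcal S$ has stalks $H^i_c(U\cap\phi^{-1}(y);\F)$. Cohomology on $Y$ commutes with directed unions, so we may replace $\mathcal S$ by a subsheaf generated by finitely many local sections, and then by a subquotient generated by one. This is the constant sheaf $\F$ on a locally closed set, extended by zero. By the sum theorem that set contains the required $Y'$. Eilenberg's inequality (\cite{F}, 2.10.25) gives in addition
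\begin{equation}\label{eil}
\dim_HX\ge\dim_HY'+\inf_{y\in Y'}\dim_H\phi^{-1}(y).
\end{equation}

Let $W$ and $\gamma$ be as in the remark. We show by induction on $\dim V$ that $D_j(V\times\R^{n_2})\ge j+\gamma$ when $V$ is a subspace of $W$ and $j\ge2$, and also when $V=\R^{n_1}$ and $j\ge3$. For $V=0$ we have $D_j\ge2j$, and the case $j=2$ is the remark. Otherwise let $\phi$ be a non-zero linear functional on $V$ whose kernel lies in $W$. By \eqref{fib}, either some fibre of the set has dimension at least $j$, or a one-dimensional set of fibres have dimension at least $j-1\ge2$. In both cases \eqref{eil} gives the claim. In particular
\begin{equation}\label{gap}
D_j(G_t)\ge j+\gamma\qquad(j\ge3).
\end{equation}

Let $n=n_1+n_2$ and $3\epsilon=\min\{\epsilon_0,\gamma/n\}$. Write $k=2l+a$ with $a\in\{0,1\}$, and define $s$ by $d=ls+a$. Since $l\ge k/3$, we have $0<s-2\le3\epsilon$. Let $G_t$ and $X$ be given by Theorem \ref{two}, and put $G=G_t^l\times\R^a$. The set $X^l\times[0,1]^a$ has cohomological and topological dimension $k$, and its upper box dimension is at most $d$.

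Conversely, repeated use of \eqref{fib} and \eqref{eil} shows that a compact subset of $G$ with $\dim_\F\ge k$ has Hausdorff dimension at least
$$j_0+D_{j_1}(G_t)+\dots+D_{j_l}(G_t)$$
for some $0\le j_0\le a$ and $0\le j_1,\dots,j_l\le n$ with $j_0+\dots+j_l\ge k$. Suppose that $b$ of the numbers $j_1,\dots,j_l$ exceed $2$. Then at most $(n-2)b$ of them are less than $2$. By \eqref{gap} the sum is at least
$$k+\gamma b+(s-2)(l-(n-1)b)\ge k+l(s-2)=d.\qedhere$$
\end{proof}

\section{Examples}

It remains to produce the families used above.

\begin{ex}\label{ex}
Let $n_1=18$, $n_2=36$ and $m=117$. For every sufficiently small $\theta$ there is a $\theta$-family.
\end{ex}

Write $\R^{18}=U\oplus U'$, where $U$ and $U'$ are copies of $\R^9$ with bases $e_i$ and $e_i'$, and write $\R^{36}=\Lambda^2U$. Let $G^*=G(\omega^*)$, where
$$\omega^*(x+y',\tilde x+\tilde y')=x\wedge\tilde x-y\wedge\tilde y.$$
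The $81$ planes spanned by $e_i,e_j'$ and the $36$ planes spanned by $e_i+e_i',e_j+e_j'$, $i<j$, are isotropic. Call them $Q_1^*,\dots,Q_m^*$ and normalize the indicated bases. Their bivectors are linearly independent. Since $\dim\Lambda^2\R^{18}=153=m+36$, they form a basis of the kernel of $\omega^*:\Lambda^2\R^{18}\to\R^{36}$. We shall show that (B) holds for all small perturbations of these data, and then choose perturbations satisfying (A).

\medskip
\emph{Loops in $G^*$.} For a finite signed sum $\Gamma$ of Lipschitz loops in $G^*$, let $[\Gamma]$ be the limit of $\Fill_{2,0}$ of inscribed polygons as their parameter steps tend to zero. The limit exists: by \eqref{iso}, a polygon with parameter steps at most $\eta$ in an $L$-Lipschitz loop on $[0,1]$ differs from any refinement by a cycle of filling cost at most $CL^2\eta$. The quantity $[\Gamma]$ is subadditive. It is unaffected by reparametrizing, joining loops, or cancelling opposite arcs. By \eqref{prism}, $[\Gamma_j-\Gamma]\to0$ if loops $\Gamma_j$ converge uniformly to $\Gamma$ with bounded Lipschitz constants.

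A \emph{tile} is a left translate of the perimeter of $[-r,r]^2\subset Q_i^*$, where $r\le1$. A loop is \emph{tileable} if it is a limit, with respect to $[\,\cdot\,]$, of finite signed sums of tiles. We claim that every Lipschitz loop is tileable.

The Lipschitz curves in $G^*$ are the horizontal lifts of Lipschitz paths in $\R^{18}$. For two paths starting at $0$, write $\alpha\sim\beta$ if their lifts from $0$ have the same endpoint and form a tileable loop. The equivalence classes form a group under concatenation. The relation is preserved under uniform limits with bounded Lipschitz constants, because the lifts then converge.

Coordinate rectangles in the planes $Q_i^*$ are tileable. Approximating by staircases, we see that every path in $U$ commutes, up to $\sim$, with every path in $U'$. In the same way, every closed path in the diagonal $\{x+x'\}$ is trivial. For a path $\beta$ in $U$ let $\beta'$ be its copy in $U'$. The pointwise sum $\alpha+\beta'$ is a limit of paths that run alternately through short pieces of $\alpha$ and $\beta'$. Therefore $\alpha+\beta'\sim\alpha\beta'$. For closed $\beta$ this gives $\beta\sim(\beta')^{-1}$. Consequently closed paths in $U$ commute with all paths in $U$.

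Now take a loop in $G^*$, which we may assume starts at $0$. It is the lift of some $\alpha+\beta'\sim\alpha\beta^{-1}$, and $\zeta=\alpha\beta^{-1}$ is a closed path in $U$ whose signed areas in all coordinate planes vanish. A closed lattice path in $U$ is a product of conjugates of elementary squares. By what we have shown, for a given lattice its class depends only on its signed areas. Approximate $\zeta$ by closed paths $\zeta_j$ of bounded length in finer and finer lattices. Their areas tend to zero, so they are equivalent to closed lattice paths whose lengths tend to zero. Hence $\zeta$ is trivial, and the claim follows.

\medskip
\emph{Property (B).} If $\omega$ is close to $\omega^*$, any two points $p,q$ of $G(\omega)$ are joined by a curve of length at most $Cd(p,q)$. Let $k$ be a large integer. For each edge $e$ choose a polygonal path $P(e)$ with the same endpoints and with $k$ steps of length at most $C|e|/k\le|e|/2$, in such a way that $P(-e)=-P(e)$.

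Let $L$ be a large constant. The $L$-Lipschitz loops in $G^*$ starting at $0$ form a compact set. So there are finitely many signed sums of tiles such that each of these loops is within $1/20$ of one of them. Let $K\ge1$ bound $\sum_jr_j^2$ for these sums, where the $r_j$ are the sizes of the tiles. It is independent of $k$ and $\theta$. We take $k$ large and $\theta$ small in terms of $L$ and $K$.

Suppose that $\omega$ and the bases of planes $Q_i$ are sufficiently close to $\omega^*$ and the bases of the $Q_i^*$, depending on $k$ and $\theta$. We claim that for each triangle $\sigma$ of diameter $1$ in $G(\omega)$,
\begin{equation}\label{tile}
P(\partial\sigma)=\partial R+\sum_j\pm\,p_j\cdot r_j\square_{i_j},\qquad M_{2,0}(R)\le\tfrac14,\quad r_j\le1,\quad\sum_jr_j^2\le K.
\end{equation}
Moreover the numbers of triangles and squares, and the distances of their vertices from $\sigma$, are bounded independently of $\sigma$.

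To see this, let $0$ be a vertex of $\sigma$. The steps of the $3k$-gon $P(\partial\sigma)$ have length at most $C/k$ also in $G^*$, so it is inscribed in one of the loops above. This gives \eqref{tile} for the unperturbed group and squares, with $M_{2,0}(R)\le1/10$. Choose such decompositions for a finite and sufficiently dense set of these $3k$-gons. In $G(\omega)$ the chosen chains have cost at most $1/8$. Add the prism from the given polygon to a nearby chosen one, and the prisms from the unperturbed squares to the perturbed ones. They cost at most $C/k+CK\theta^2\le1/8$. This proves \eqref{tile}.

Now assume the hypothesis of (B) in $G(\omega)$. For $s'\in(s,3]$ fill each $\square_i$ by a chain with $M_{s',0}\le2\sqrt\theta\le1/(4K)$. By \eqref{tile} and scaling we obtain, for every triangle $\sigma$, a chain $R_{s'}(\sigma)$ with
\begin{equation}\label{half}
\partial R_{s'}(\sigma)=P(\partial\sigma),\qquad M_{s',0}(R_{s'}(\sigma))\le|\sigma|^{s'}/2.
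\end{equation}
For some number $L(s')$ it has at most $L(s')$ triangles, all within distance $L(s')|\sigma|$ of $\sigma$. We call them the children of $\sigma$. Their diameters are at most $2^{-1/3}|\sigma|$.

Let $z_1$ be a fine polygon inscribed in the unit circle of the $e_1e_2$-plane, and let $T_1$ be any filling of it. Choose $s_g\in(s,3]$ non-increasing and tending to $s$ so slowly that $L(s_g)=O(g)$. Define $T_{g+1}=R_{s_g}(T_g)$ by linearity. Let $X$ be the closure of the set of vertices of the triangles of $T_1$ and all their descendants.

The descendants of a triangle $\sigma$ of generation $g$ stay within $O(g|\sigma|)$ of it, so $X$ is compact. For each $s'>s$, the sum of $|\sigma|^{s'}$ over all generations is finite by \eqref{half}. Thus there are $O(\rho^{-s'})$ triangles of diameter at least $\rho$, and their generations are $O(\log(1/\rho))$. Using these triangles and their children we cover $X$ by $O(\rho^{-s'}\log(1/\rho))$ balls of radius $O(\rho\log(1/\rho))$. Hence the upper box dimension of $X$ is at most $s$.

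The cycles $z_g=\partial T_g=P^{g-1}z_1$ stay within $C\mesh z_1$ of the circle, and their projections to the $e_1e_2$-plane wind once around $0$. Let $A\subset X$ be the closure of the set of their vertices. The winding number defines a class in $\check H^1(A;\F)$ with value $1$ on every $z_g$. This class does not extend to $X$, because $z_g$ bounds $T_g$ in $X$ and $\mesh T_g\to0$. So $\dim_\F X\ge2$, and (B) is proved.

\medskip
\emph{Property (A).} We use the generalized trisecant lemma (\cite{CC}, Proposition 2.6). It says that if an irreducible variety of dimension $n$ spans $\mathbb{CP}^r$ and $m\le r-n$, then the span of $m$ general points of the variety meets it only in those points. The Grassmannian of planes in $\mathbb C^{18}$ has $n=32$ and $r=152$, and $117\le120$. Open sets of real planes are Zariski dense in it. We can therefore choose real planes $Q_i$, arbitrarily close to the $Q_i^*$, with unit bivectors $q_i$, such that every decomposable bivector in the span of $q_1,\dots,q_m$ is a multiple of some $q_i$.

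The tangent space $\mathcal T_i$ at $q_i$ to the cone of decomposable bivectors has dimension $33$, and $33+116<153$. So we may also assume that the $q_j$, $j\ne i$, are independent modulo $\mathcal T_i$, and we can choose a bivector $w_i$ outside the span of these $q_j$ and $\mathcal T_i$. For a small $\tau>0$ put
$$q_i(t)=q_i+\tau t_iw_i,\qquad t\in[0,1]^m.$$
Let $\omega_t$ be the linear map on $\Lambda^2\R^{18}$ that vanishes on all $q_i(t)$ and agrees with $\omega^*$ on $\Lambda^2U$. It is surjective and continuous in $t$. It is as close to $\omega^*$ as we please, so (B) holds.

The isotropic planes of $G_t$ correspond to the decomposable bivectors in the span of the $q_i(t)$. If $t_i=0$, then $Q_i$ is isotropic. Conversely, by compactness, when $\tau$ is small every such bivector is a multiple of
$$q=q_i(t)+\sum_{j\ne i}c_jq_j(t)$$
for some $i$, with $\beta=\tau t_i+\sum_{j\ne i}|c_j|$ small. By the choice of $w_i$, the distance from $q-q_i$ to $\mathcal T_i$ is at least a fixed positive multiple of $\beta$. Since $q$ is decomposable, this distance is $O(\beta^2)$. Hence $\beta=0$, that is, $t_i=0$ and $q=q_i$. This proves (A) and completes the construction.

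\end{document}
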